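\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}\newcommand{\WW}{\mathbb W}
\newcommand{\K}{\mathcal K}\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\g}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}\newcommand{\fs}{\mathfrak s}\newcommand{\fp}{\mathfrak p}
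\newcommand{\ot}{\otimes}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\SkAlg}{SkAlg}

\title[A Langlands classification for skein categories]{A Langlands classification for skein categories of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, and let $G$ be a connected reductive group with simply connected derived subgroup, such as $GL_N$ or $SL_N$. We show that for generic $q$ the $G$-skein category of $\Sigma$ is glued from finitely many simple algebras, and we identify them. They are the skein algebras of the standard Levi subgroups $L\subset G$, with one marked point coloured by a minuscule weight $\nu$.

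It follows that every simple module has a unique lowest type, of the form $(2g-2)(\rho-\rho_L)+\nu$, and that simple modules are classified by Levi data. We also determine all prime ideals of the skein category and the inclusions between them.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A reductive group $G$ and an oriented surface $\Sigma$ determine a skein category $\cC$, whose modules quantize sheaves on the stack of $G$-local systems on $\Sigma$. For each dominant weight $\lambda$ it has an object $V_\lambda$, a single point of $\Sigma$ coloured by $\lambda$. We write $E_\lambda=E^G_\lambda$ for its endomorphism algebra, so that $E_0$ is the skein algebra $\SkAlg_G(\Sigma)$. We call $\lambda$ a \emph{type} of a module $M$ if $M(V_\lambda)\neq0$.

On the torus, $\cC$-modules are strongly equivariant quantum $D$-modules on $G$. Jordan and Vazirani \cite{JV} studied the basic example through the action of elliptic braid groups, and proposed using this action to find the structure of the whole category. In this paper we answer the corresponding question for closed surfaces of every genus $g\geq2$.

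Let $I_{<\lambda}\subset E_\lambda$ be the ideal spanned by morphisms factoring through some $V_\mu$ with $\mu<\lambda$. Call a weight \emph{critical} if it has the form
$$\lambda=(2g-2)(\rho-\rho_L)+\nu,$$
where $L$ is a standard Levi subgroup and $\nu$ is a minuscule weight of $L$, possibly zero, which is trivial on $Z(L)^\circ$. There is one critical weight for each $L$ and each character of $\pi_0(Z(L))$. The following is proved as Theorems \ref{thm-simple}, \ref{thm-iso} and \ref{thm-class}.

\begin{theorem*}
Let $G$ be connected reductive with simply connected derived subgroup, let $g\geq2$, and let $q$ be transcendental.
\begin{enumerate}
\item The algebra $E_\lambda/I_{<\lambda}$ is zero unless $\lambda$ is critical. If $\lambda$ is critical, then
$$E^G_\lambda/I_{<\lambda}\;\cong\;E^L_\nu,$$
and this algebra is simple, with centre the ground field.
\item Every simple $\cC$-module $M$ has a least type $\lambda$, which is critical. Sending $M$ to $M(V_\lambda)$ gives a bijection from simple $\cC$-modules to triples $(L,\nu,N)$, with $N$ a simple $E^L_\nu$-module.
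\item Every prime ideal of $\cC$ is primitive. The poset of prime ideals is isomorphic to the set of critical weights under the dominance order.
\end{enumerate}
\end{theorem*}

For example, the $GL_N$-skein category has exactly $2^{N-1}$ prime ideals. They are indexed by the compositions $(n_1,\ldots,n_k)$ of $N$, ordered by refinement, and the corresponding simple algebras are
$$\SkAlg_{GL_{n_1}}(\Sigma)\ot\cdots\ot\SkAlg_{GL_{n_k}}(\Sigma).$$
Part (2) resembles the Langlands classification for real groups, in the form given by Vogan's lowest $K$-types \cite{Vo}. The modules with $L=G$ play the role of the tempered representations, and we do not classify them further.

The proof has four steps. A short computation in the surface braid group first confines the minimal types to the polytope with vertices $W\cdot(2g-2)\rho$. Next we construct surjections $E^G_\lambda\to E^L_\nu$ by restricting diagrams from $G$ to $L$. This requires a vector field on $\Sigma$, and the shift by $(2g-2)(\rho-\rho_L)$ is what cancels its zeros.

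The remaining steps show that these surjections account for everything. We prove that every ideal is detected at $q=1$. This is not formal, because our algebras are not complete at $q=1$, and the proof passes through $p$th roots of unity for large primes $p$. An ideal therefore determines a symplectic leaf of the character variety. Finally we take the ``determinant'' of the surface braid relation along this leaf, to first order in $q-1$. The result says that a certain combination of Casimir operators has trace zero. Inside the polytope this operator is positive semi-definite, and the case of equality produces the Levi subgroup.

\subsection{Comparison with genus one}
Gunningham, Jordan and Vazirani \cite{GJV2} showed that the $GL_N$-skein category of the torus is Morita equivalent to its skein algebra. For general $G$ they conjectured a decomposition indexed by cuspidal data \cite{GJV1}. Our theorem is the counterpart of that decomposition in higher genus, and it has a different shape. The only discrete data are central characters of Levi subgroups. Moreover, for non-abelian $G$ the empty skein never generates its block.

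In \cite{GJV2} it is also conjectured that $\cC$-mod has a compact projective generator in every genus, in analogy with \cite{BGR}, and a proof for $SL_2$ by Detcherry and Jordan is reported. That statement amounts to a bound on the minimal types, such as the one in our first step. Our subject is which types occur, and what lies over them.

\subsection{Relation to other work}
Polytopes like ours occur in the work of \v Spenko and Van den Bergh \cite{SVdB}, and related bounds for equivariant $D$-modules are due to McGerty and Nevins \cite{MN}. We compute braid eigenvalues with the ribbon element, as in \cite{OR,JV}. Our restriction map is related to the parabolic defects of \cite{JLSS}, and the role of the Euler characteristic in it to the background charge in Runkel's string-net models \cite{Ru}.

Determinant obstructions to finite-dimensional modules are classical; see for instance \cite{CBS}. Studying ideals by splitting off a Weyl algebra along a leaf is a method of Losev; see his appendix to \cite{ES}. At roots of unity we use the Frobenius Poisson orders of Ganev, Jordan and Safronov \cite{GaJS}. The idea of applying such specializations to generic skein theory is attributed to Etingof in \cite{JR}.

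\subsection{Outline}
Section \ref{sec-comb} collects the combinatorics of critical weights. In Section \ref{sec-skein} we recall skein categories and carry out the braid computation, and in Section \ref{sec-res} we construct the restriction maps. Section \ref{sec-limit} treats the classical limit, and Section \ref{sec-trace} the trace identity. The main results are proved in Section \ref{sec-main}.

\section{Combinatorics: critical weights}\label{sec-comb}
Throughout, $g\geq2$, and $G$ is a connected complex reductive group whose derived subgroup $G'$ is simply connected. Let $\Lambda$ be its weight lattice and $\Delta$ the set of simple roots. We write $\mu\le\lambda$ if $\lambda-\mu\in\NN\Delta$. Fix a $W$-invariant positive definite form $\la\,,\ra$ on $\Lambda$, with values in $\frac1d\ZZ$ and with $\la\alpha,\alpha\ra\in2\ZZ$ for roots $\alpha$. It determines an invariant form on $\g$, and identifies weights with elements of the Cartan subalgebra.

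For $J\subset\Delta$ let $L_J$ be the standard Levi subgroup. It satisfies the same hypotheses as $G$. Let $\rho_J$ be the half-sum of its positive roots, and put
$$\chi_J=(2g-2)(\rho-\rho_J),$$
which is a character of $L_J$. A weight is \emph{$J$-minuscule} if its pairing with every positive coroot of $L_J$ is $0$ or $1$. Each coset of $\ZZ J$ in $\Lambda$ contains exactly one $J$-minuscule weight, and it is the least $J$-dominant weight in the coset.

\begin{definition}
A weight is \emph{critical} if it equals $\chi_J+\nu$ for some $J\subset\Delta$ and some $J$-minuscule $\nu\in\Lambda\cap\QQ J$.
\end{definition}

\begin{lemma}\label{lem-comb}
Let $\lambda=\chi_J+\nu$ and $\lambda'=\chi_{J'}+\nu'$ be critical.
\begin{enumerate}
\item We have $(2g-2)\rho-\lambda\in\sum_{\alpha\in J}\QQ_{>0}\,\alpha$, and $\la\lambda,\alpha^\vee\ra\geq2$ for $\alpha\in\Delta\setminus J$. In particular $\lambda$ is dominant and determines $(J,\nu)$.
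\item If $\mu$ is dominant and $\mu-\lambda\in\NN\Delta+\ZZ J$, then $\mu\geq\lambda$.
\item We have $\lambda'\le\lambda$ if and only if $J\subset J'$ and $\lambda-\lambda'\in\ZZ J'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The weight $(2g-2)\rho-\lambda=(2g-2)\rho_J-\nu$ lies in $\QQ J$ and pairs positively with $J$. So its coefficients are positive, and it pairs non-positively with the other simple coroots. This proves (1).

For (2), write $\mu=\lambda+\beta_1+\beta_2$ with $\beta_1\in\ZZ J$ and $\beta_2\in\NN(\Delta\setminus J)$. Then $\lambda+\beta_1=\mu-\beta_2$ is $J$-dominant, so $\beta_1\in\NN J$. In (3), necessity follows from (1) and sufficiency from (2).
\end{proof}

\section{Quantum algebras, skein categories and surface braids}\label{sec-skein}
\subsection{The quantum group}
Let $\K$ be a field containing $\QQ(v)$, and put $q=v^d$. Let $\Rep_q(G)$ be the ribbon category of finite-dimensional $U_q(\g)$-modules with weights in $\Lambda$. Its simple objects are the $V_\lambda$; those of a Levi subgroup $L$ are written $V^L_\lambda$. We write $q^\beta$ for the operator acting on weight $\mu$ by $q^{\la\beta,\mu\ra}$. The pivotal element is $q^{2\rho}$, and the twist $\theta$ acts on $V_\lambda$ by $q^{\la\lambda,\lambda+2\rho\ra}$.

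The braiding $\sigma$ and its inverse are sums of terms indexed by $\beta\in\NN\Delta$. We choose the coproduct so that, at every crossing, \emph{the $\beta$-term raises the weight of the lower strand by $\beta$ and lowers that of the upper strand by $\beta$}. The terms with $\beta\in\NN J$ make up the braiding of $L_J$. On a product of highest weight vectors of weights $\lambda$ and $\mu$, the braiding is $q^{\la\lambda,\mu\ra}$ times the flip.

\subsection{The skein category}
Let $\Sigma^\circ$ be $\Sigma$ with an open disc removed, and let $\cC$ and $\cC^\circ$ be the skein categories of $\Sigma$ and $\Sigma^\circ$. Their objects may be taken to be those of $\Rep_q(G)$, placed at a point near $\partial\Sigma^\circ$. Morphisms are coloured ribbon graphs in the thickened surface, modulo local relations. The functor $\cC^\circ\to\cC$ is full. We write $E(X)=\cC(X,X)$ and $E_\lambda=E(V_\lambda)$, adding a superscript when the group is not $G$. A \emph{module} is a contravariant linear functor from $\cC$ to vector spaces.

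We use the following description from \cite{BBJ1,BBJ2,Co}; see also \cite{GJS}. There is an algebra $A=\cO_q(G)^{\ot2g}$, with product twisted by $R$-matrices, which quantizes the Fock--Rosly bracket on $G^{2g}$. It has a quantum moment map $\cO_q(G)\to A$, quantizing the product of commutators. The algebra $\cO_q(G)$ acts on each $Y\in\Rep_q(G)$ through the double braiding, and
\begin{equation}\label{eq-hom}
\cC^\circ(X,Y)=\Hom_{U_q(\g)}(X,A\ot Y),\qquad \cC(X,Y)=\Hom_{U_q(\g)}(X,A\ot_{\cO_q(G)}Y).
\end{equation}
Composition is that of equivariant maps of $A$-modules. The skein algebra $Z$ of $\Sigma^\circ$ is the space of invariants in $A$. It maps to each $E(Y)$, acting on $A\ot_{\cO_q(G)}Y$ by right multiplication on $A$.

\subsection{Surface braids}
Let $X$ be simple, and regard $X\ot Y$ as a pair of points. Let $a_i,b_i\in E(X\ot Y)$ be the framed braids carrying the first point around standard generators of $\pi=\pi_1(\Sigma)$. With suitable orientations,
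\begin{equation}\label{eq-surface}
\prod_{i=1}^g[a_i,b_i]=(\sigma_{Y,X}\sigma_{X,Y})^{-1}\,\theta_X^{2g-2}.
\end{equation}
Suppose further that $Y=X\ot Y'$, and let $b_i'$ carry the second point around the same loop as $b_i$. Then $b_i'$ is obtained from $b_i$ by composing on both sides with braids in a disc, and $[a_i,b_i']$ is conjugate to $\sigma_{X,X}^2$. These are the relations (FTR) and (ER1) of \cite[Section 5]{BG}, where the generator linking two strands is the inverse double braiding.

\begin{proposition}\label{prop-bound}
Suppose $I_{<\lambda}\neq E_\lambda$, and let $J=\{\alpha\in\Delta:\la\lambda,\alpha^\vee\ra\le1\}$. Then
$$(2g-2)\rho-\lambda\in\sum_{\alpha\in J}\QQ_{>0}\,\alpha.$$
\end{proposition}
\begin{proof}
Let $\omega$ be a dominant weight such that $\lambda-2\omega$ is dominant. Work modulo morphisms factoring through weights below $\lambda$. Then $V_\omega\ot V_\omega\ot V_{\lambda-2\omega}$ is isomorphic to $V_\lambda$, which is non-zero. So braids in a disc act on it by scalars, which we read off from the highest weight vector.

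In particular $b_i'$ is proportional to $b_i$, and $[a_i,b_i]=q^{2\la\omega,\omega\ra}$. Now \eqref{eq-surface} gives
$$2g\la\omega,\omega\ra=-2\la\omega,\lambda-\omega\ra+(2g-2)\la\omega,\omega+2\rho\ra,$$
that is, $\la\omega,(2g-2)\rho-\lambda\ra=0$. We may take for $\omega$ any character of $G$, or a fundamental weight attached to any $\alpha\notin J$. Hence $(2g-2)\rho-\lambda\in\QQ J$. It pairs positively with $J$, so its coefficients are positive.
\end{proof}

\section{Parabolic restriction of skeins}\label{sec-res}
Fix $J\subset\Delta$, and write $L=L_J$ and $\chi=\chi_J$. The \emph{degree} of a weight is its class in $\Lambda/\ZZ J$. Let $V$ be a sum of modules $V_\lambda$ whose highest weights all have the same degree, lie in $\chi+\QQ J$, and satisfy $\la\lambda,\alpha^\vee\ra\geq1$ for $\alpha\notin J$. Let $V^\tp$ be the part of $V$ in that degree. It is a $U_q(\mathfrak l)$-module, which we write as $\overline V\ot\K_\chi$. For critical $\lambda=\chi+\nu$ and $V=V_\lambda$ we have $\overline V=V^L_\nu$.

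\begin{theorem}\label{thm-res}
There is a surjective algebra homomorphism $\tau_J:E(V)\to E^L(\overline V)$. It kills every morphism factoring through $V_\mu$, unless $\mu-\lambda\in\NN\Delta+\ZZ J$.
\end{theorem}

The proof occupies this section.

\subsection{Restriction of diagrams}
Consider a surface with a nowhere vanishing vector field $\xi$, and a coloured diagram $\Gamma$ drawn on it. We treat crossings as coupons. Isotope $\Gamma$ so that its edges enter and leave coupons in the direction of $\xi$. Each edge $e$ then has an integer rotation number $r(e)$ relative to $\xi$. In the evaluation of a planar diagram, the pivotal structure contributes the total power $(q^{2\rho})^{r(e)}$ along $e$; this fixes our sign for $r(e)$.

Put $\kappa=q^{2\rho-2\rho_J}$. It is grouplike and central in $U_q(\mathfrak l)$, and it is the ratio of the pivotal elements of $G$ and $L$. Define the $L$-diagram $\Res\Gamma$ by restricting all colours and coupons to $U_q(\mathfrak l)$ and inserting $\kappa^{r(e)}$ on each edge $e$. Inside a disc, $\Gamma$ and $\Res\Gamma$ evaluate to the same linear map. So $\Res$ respects isotopy and local relations.

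\subsection{The punctured surface}
Choose $\xi$ on $\Sigma^\circ$. We draw a morphism of $\cC^\circ$ as a diagram whose input and output lie side by side on the boundary, and measure rotation so that the identity has rotation number zero. To compose, we lay the second diagram over the first and join the two middle ends. Applying $\Res$, with the inclusion of $V^\tp$ at the input and the projection to $V^\tp$ at the output, gives a linear map
$$\tau^\circ:\cC^\circ(V,V)\longrightarrow\cC^\circ_L(V^\tp,V^\tp)\cong\cC^\circ_L(\overline V,\overline V).$$
The last map is the algebra isomorphism which cancels $\K_\chi$ in \eqref{eq-hom}.

Consider a composite $V\to V_\mu\to V$, and expand the crossings between the two layers into their $\beta$-terms. The coupons of the lower layer preserve degree, and the crossings can only raise it. So in each term the middle edge has the degree of $\lambda+\sum\beta$, summed over those crossings. If some term is non-zero, then $V_\mu$ has a weight of this degree, and $\mu-\lambda\in\NN\Delta+\ZZ J$.

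If instead the middle colour is $V$, then in each non-zero term every $\beta$ lies in $\NN J$ and the middle edge lies in $V^\tp$. What remains is the composite of the two $L$-diagrams. Thus $\tau^\circ$ is an algebra homomorphism with the stated vanishing property.

\subsection{Closing the surface}
We show that the composite of $\tau^\circ$ with the map to $E^L(\overline V)$ factors through $E(V)$. Choose points $x\neq y$ in the removed disc. Projecting ribbon graphs to $\Sigma$ presents $E(V)$ by diagrams with input at $x$ and output at $y$. The relations are the local ones away from $x$ and $y$, together with two moves. A strand may be pushed across $x$, acquiring a crossing over the input edge. It may also be pushed across $y$, acquiring a crossing under the output edge.

By the Poincar\'e--Hopf theorem we can extend $\xi$ over the disc with zeros of index $n=1-g$ at each of $x$ and $y$. Given a diagram, apply $\Res$ together with the inclusion and projection as before. Then join the two ends coloured $\K_\chi$ by a fixed arc in the disc, letting it cross other strands by the ordinary flip. The flip is $U_q(\mathfrak l)$-linear, natural and multiplicative, because $\chi$ is a character of $L$. We obtain an element of $E^L(\overline V)$. On diagrams coming from $\Sigma^\circ$ it agrees with $\tau^\circ$ up to a non-zero constant, so it remains to check the two moves.

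At $x$ the input edge is the lower strand and lies in $V^\tp$, so its degree cannot be raised. The new crossing is therefore the $L$-braiding with $\overline V\ot\K_\chi$. This consists of the braiding with $\overline V$, the flip with $\K_\chi$, and a factor $q^{\pm\chi}$ on the moving strand. Passing the zero of $\xi$ also changes the rotation number of that strand by $\pm n$. So the two sides of the move differ by the corresponding move for $L$, and by an insertion of
\begin{equation}\label{eq-defect}
(q^{\chi}\kappa^{\epsilon n})^{\pm1},
\end{equation}
where the sign $\epsilon$ depends only on orientation conventions.

To find $\epsilon$, note that this local computation applies to any index $n$ and any dominant character $\chi$ of $L$. Take a radial field, so that $n=1$, and take $V=V_\chi$. Let the input edge spiral once around $x$. The spiral has rotation number zero, and the flip on $\K_\chi$ has trivial twist, so our recipe gives it the value of a straight edge. One move turns the spiral into a curl, with value $q^{\pm\la\chi,\chi+2\rho\ra}$. On the other hand, \eqref{eq-defect} gives $q^{\pm\la\chi,\chi+2\epsilon\rho\ra}$. Hence $\epsilon=1$.

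For $n=1-g$ and $\chi=\chi_J$ the insertion \eqref{eq-defect} is therefore trivial. The argument at $y$ is the same, since the projection to $V^\tp$ kills the terms which lower the degree of the upper strand. This defines $\tau_J$.

\subsection{Surjectivity}
The algebra $E^L(\overline V)$ is graded by homology classes in $H_1(\Sigma;\QQ\Lambda/\QQ J)$. For a character $\omega$ of $L$ and a generator $\gamma$ of $\pi$, or its inverse, let $t_{\omega,\gamma}$ be the loop $\gamma$ coloured by $\K_\omega$. It is invertible. Conjugation by it acts on the class $c$ by $q^{\pm2(\gamma\ot\omega)\cdot c}$, and these scalars separate the classes.

Suppose $\omega$ is a character of $G$, or a fundamental weight attached to some $\alpha\notin J$. Split each $V_\lambda$ into $V_\omega\ot V_{\lambda-\omega}$, carry $V_\omega$ around $\gamma$, and merge. Under $\tau_J$ this gives a non-zero multiple of $t_{\omega,\gamma}$ on the corresponding summand of $\overline V$. Such $\omega$ generate the characters of $L$. So the image of $\tau_J$ contains every $t_{\omega,\gamma}$, and is therefore a graded subalgebra.

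View $\Sigma^\circ$ as a disc with $2g$ bands. The target is spanned by diagrams with one coupon, and one edge through each band, coloured by simple modules $V^L_{\mu_i}$. After multiplying by elements $t_{\omega,\gamma}$, we may assume each $\mu_i$ is dominant for $G$. We colour the two ends by $V^\tp$. By absorbing braidings into the coupon, we redraw the diagram so that the incoming edges all enter on one side of the coupon and the outgoing edges leave on the other. We do this so that the only crossings are of incoming edges under outgoing ones.

The coupon is now a map between the top-degree parts of two tensor products of $V$ and the $V_{\mu_i}$. It extends to a $U_q(\g)$-map, because a vector of top degree which is highest for $L$ is highest for $G$. Let $\Gamma$ be the resulting $G$-diagram, and take the homogeneous component of $\tau_J(\Gamma)$ in which every band carries its top degree. There the incoming edges cannot be raised, so all crossings reduce to those of $L$. This component is thus a non-zero multiple of the given diagram. This proves Theorem \ref{thm-res}. \qed

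\begin{remark}\label{rem-trans}
Two properties are visible on $\Sigma^\circ$. First, for $J\subset J'$ the map $\tau_J$ is the composite of $\tau_{J'}$ with the restriction map from $L_{J'}$ to $L_J$. Second, $\tau^\circ$ is regular at $q=1$. There it restricts an equivariant function $G^{2g}\to\End(V)$ to $L^{2g}$ and takes its component in $\End(V^\tp)$.
\end{remark}

\section{The classical limit}\label{sec-limit}
In this section and the next, $R=\CC[[\hbar]]$, $\K=\CC((\hbar))$ and $q=e^\hbar$. Our algebras are not completed. We call a representation \emph{neutral} if $Z(G)^\circ$ acts on it trivially.

\subsection{The character variety}\label{sec-charvar}
Let $\Y=\Hom(\pi,G)\subset G^{2g}$ and $\X=\Y/\!/G$. The scheme $\Y$ is irreducible of codimension $\dim G'$ \cite{Li,LS}. Being a generically smooth local complete intersection, it is reduced. Its general point has closed orbit and stabilizer $Z(G)$.

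Let $\phi\in\Y$ have closed orbit. Write $H$ for its stabilizer and $K$ for the centralizer of $H$. Both are reductive, and $\phi(\pi)\subset K$. Put
$$\fk=\g^H,\qquad\fz=\fk\cap\mathfrak h=\fk^{\pi}=\fk^K.$$
Luna's theorem \cite{Luna} provides an $H$-stable affine slice $S\subset\Y$ through $\phi$, with $S/\!/H\to\X$ \'etale. Under this map $(\cO(\Y)\ot X)^G$ pulls back to $(\cO(S)\ot X)^H$, for every $G$-module $X$. The tangent space $T_\phi S=H^1(\pi,\g)$ is an $H$-summand of $\g^{2g}$.

Since $\fk^\pi=\fk^K$, the relation map $K^{2g}\to K$ has constant rank near $\phi$. So $S^H$ is smooth at $\phi$, with tangent space $H^1(\pi,\fk)$. It maps \'etale to the stratum of $\X$ with stabilizer type $H$. We call the components of these strata \emph{leaves}; there are finitely many, and they are defined over $\overline\QQ$. By Goldman's formulas \cite{Go1,Go2}, Hamiltonian vector fields are tangent to the leaves, and on each leaf the bracket is inverse to the cup product form on $H^1(\pi,\fk)$. Hence every closed Poisson subvariety of $\X$ is a union of leaves.

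\subsection{Integral forms}
Lusztig's form of $\cO_q(G)$ \cite[Chapter 29]{Lu2} gives an algebra $A_B$ over any $\ZZ[v^{\pm1}]$-algebra $B$. Taking $B=R$ in \eqref{eq-hom} defines $\cC_R(X,Y)$ and $E_R(X)$. From now on $Z$ denotes the invariants in $A_R$.

Choose a $W$-invariant lattice polytope with $0$ in its interior. Let $F_nA_B$ consist of the tensors of matrix coefficients whose highest weights lie in the $n$th dilate. This is an algebra filtration by finite free $B$-modules.

\begin{lemma}\label{lem-flat}\
\begin{enumerate}
\item If $B$ is noetherian and $v-1$ lies in its Jacobson radical, then the Rees algebra of $A_B$ is graded noetherian on both sides. Each $E_R(X)$ is noetherian.
\item For neutral $X$ and $Y$, the module $\cC_R(X,Y)$ is torsion-free, with reduction $(\cO(\Y)\ot\Hom(X,Y))^G$ modulo $\hbar$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Modulo $v-1$ the Rees algebra is commutative. It is finitely generated, by Gordan's lemma and the surjectivity of Cartan products of dual Weyl modules. So its $(v-1)$-adic associated graded is noetherian. Each degree is finite over $B$, so by Krull's intersection theorem two nested graded ideals with the same associated graded coincide. This gives the first claim. The second follows by taking invariants, which is exact over $R$. (Over a field, compare \cite{BFR1}.)

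(2) The reduction is read off from \eqref{eq-hom}. The characters of $G$, as elements of $\cO_q(G)$, act by $1$ on both $A_R$ and $Y$. So the tensor product may be taken over $\cO_q(G')$. Tensor $A_R$ with a free resolution of $Y$. We get a complex of torsion-free $R$-modules whose reduction computes $\mathrm{Tor}^{\cO(G')}(\cO(G^{2g}),Y)$. This vanishes in positive degrees, because $\Y$ has the expected codimension. By universal coefficients, $H_0$ of the complex is torsion-free.
\end{proof}

Let $p$ be a large prime, $\Phi_p$ the cyclotomic polynomial, and $\zeta$ the image of $v$ in $\ZZ[v]/\Phi_p$. We recall the properties of the quantum Frobenius that we need; see \cite[Section 8]{Lu1}, \cite[Sections 3 and 4]{GaJS} and \cite{BFR2}.
\begin{enumerate}
\item[(F1)] There is a central equivariant embedding $\mathrm{Fr}:\ZZ[\zeta][G^{2g}]\to A_{\ZZ[\zeta]}$. It sends $F_n$ to $F_{pn}$, and modulo $\zeta-1$ it is the $p$th power map.
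\item[(F2)] It intertwines the classical and quantum moment maps, and $\mathrm{Fr}\,\cO(G)$ acts on representations through the counit.
\item[(F3)] Commutators of lifts, divided by $\Phi_p$, induce a non-zero multiple of the Fock--Rosly bracket on $\QQ(\zeta)[G^{2g}]$.
\item[(F4)] Invariants in $A_{\QQ(\zeta)}$ lift to invariants over $\QQ[v]_{(\Phi_p)}$.
\end{enumerate}
The hypotheses on $G$ vary in these sources, so we indicate why the statements apply here. Since $v^p=1$, the $R$-matrix acts as the identity when one leg acts on a Frobenius pull-back. This gives centrality and (F2). On lifts of two such vectors, with $q=\zeta^d(1+\varepsilon)$, it acts as $1+p^2\varepsilon\,r$ modulo $\varepsilon^2$, where $r$ is the classical $r$-matrix. Indeed, only the Cartan factor and the terms $E_\beta^{(p)}\ot F_\beta^{(p)}$ contribute at first order. The commutation relations of $A$ are given by $R$-matrices, so (F3) follows just as at $q=1$. Finally, (F4) holds because $A$ has a good filtration.

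\subsection{Ideals are detected at $q=1$}
For an ideal $I\subset E(V)$ we write $I_R=I\cap E_R(V)$.

\begin{theorem}\label{thm-detect}
Let $V$ be neutral, and let $I'\subsetneq I$ be two-sided ideals of $E(V)$. Then $Q=I_R/I'_R$ satisfies $Q\neq\hbar Q$.
\end{theorem}
\begin{proof}
Suppose $Q=\hbar Q$, so that $\hbar$ is bijective on $Q$. Choosing generators of $Q$ as a right module embeds $E_R(V)$, modulo the left annihilator of $Q$, into some $Q^m$. Now $\hbar$ is bijective on every left submodule $N\subset Q^m$, since the chain $\hbar^{-k}N$ stabilizes. Hence there are a proper ideal $I''\subset E(V)$ and an element $b\in E_R(V)$ with
$$(v-1)b\equiv1\pmod{I''}.$$
Let $M$ be the quotient of $A\ot_{\cO_q(G)}V$ by the images of all elements of $I''$. It is non-zero, because $\Hom_{U_q(\g)}(V,M)=E(V)/I''$. The algebra $E(V)/I''$ acts on it by $A$-module maps.

\emph{Choice of a prime.} Lift $b$ to a map $V\to A_R\ot V$. It is defined over a finitely generated normal subring $B_0\subset R$ containing $v^{\pm1}$. Let $B$ be the localization of $B_0$ at $1+(v-1)B_0$. Let $M_B\subset M$ be the image of $A_B\ot V_B$, filtered by the images of $F_nA_B\ot V_B$. By Lemma \ref{lem-flat}, the $B$-torsion in $\operatorname{gr}M_B$ is finitely generated over the Rees algebra. So it is killed by a single non-zero $s\in B$.

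Since $B_0/(v-1)$ maps to $\CC$, for almost all $p$ there is a maximal ideal $\mathfrak n\subset B$ containing $p$ and $v-1$. It contains $\Phi_p(v)$, and we choose a height one prime $\fp$ with $\Phi_p(v)\in\fp\subset\mathfrak n$. Distinct $p$ give distinct $\fp$, so for large $p$ we have $s(v-1)\notin\fp$. Then $B/\fp$ has characteristic zero, and $M_B\ot B_\fp$ is free over the discrete valuation ring $B_\fp$. Let $F$ be an algebraic closure of the fraction field of $B/\fp$. We conclude that $M_F=M_B\ot_BF$ is non-zero.

Choose a valuation ring $O$ of $F$ dominating $(B/\fp)_{\mathfrak n}$. By (F1), and Nakayama's lemma in each degree of the Rees algebra, $A_O$ is finite over $\mathrm{Fr}\,O[G^{2g}]$. So $M_O=M_B\ot_BO$ is a finite $O[G^{2g}]$-module.

\emph{The support.} The annihilator of $M_F$ in $F[G^{2g}]$ is $G$-stable, and by (F2) the support lies in $\Y$. Given an invariant function $f$, lift $\mathrm{Fr}(f)$ to an invariant $z$ by (F4). Both left and right multiplication by $z$ act on $M$. Their difference, divided by $\Phi_p$, sends $a\ot w$ to $\Phi_p^{-1}[z,a]\ot w$, and so preserves $M_B\ot B_\fp$. By (F3), the induced operator on $M_F$ lifts a non-zero multiple of the Hamiltonian vector field of $f$. So the image of the support in $\X$ is a non-empty closed Poisson subvariety, and contains a leaf.

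Fix in advance one point of $\Y(\overline\QQ)$ with closed orbit over each leaf. For large $p$ these finitely many points are defined over $O$, and one of them lies in the support of $M_F$. The fibre of $M_O$ at this $O$-point is a non-zero finite $O$-module on which $(\zeta-1)b=1$. Since $\zeta-1$ lies in the maximal ideal of $O$, this contradicts Nakayama's lemma.
\end{proof}

\begin{corollary}\label{cor-prime}
If $V\ne0$ is neutral and $Z(G)$ acts on it by a character, then $E(V)$ is prime.
\end{corollary}
\begin{proof}
The reduction $(\cO(\Y)\ot\End V)^G$ is torsion-free over the domain $\cO(\X)$ and generically central simple, so it is prime. By Theorem \ref{thm-detect}, non-zero ideals of $E(V)$ have non-zero reductions.
\end{proof}

\section{The trace identity}\label{sec-trace}
\subsection{Multiplicities along a leaf}
Let $V_\lambda$ be neutral, let $I'\subsetneq I$ be ideals of $E_\lambda$, and put $Q(V_\lambda)=I_R/I'_R$. When $I=E_\lambda$ we also define $Q(X)$ for every neutral $X$, as the image of $\cC_R(V_\lambda,X)$ in $\cC(V_\lambda,X)/\cC(V_\lambda,X)I'$. Each $Q(X)$ is a torsion-free $(E_R(X),Z)$-bimodule. Its reduction $Q_0(X)$ modulo $\hbar$ is a coherent sheaf on $\X$, supported within the support of $Q_0(V_\lambda)$.

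That support is non-empty by Theorem \ref{thm-detect}. It is Poisson, since for $z\in Z$ the derivation $\hbar^{-1}[z,-]$ preserves $I_R$ and $I'_R$. Choose a leaf $\cS$ which is open in the support, and a representation $\phi$ with closed orbit over a general point of $\cS$. We use the notation of Section \ref{sec-charvar}.

Pulled back to $S/\!/H$, the sheaf $Q_0(X)$ is a module over $(\cO(S)\ot\End X)^H$, and in particular over $\End_H(X)$. So it decomposes as
$$\bigoplus_U\Hom_H(U,X)\ot Q_U,$$
where $U$ runs over the simple $H$-modules in $X$. By functoriality, $Q_U$ does not depend on $X$. Let $n_U\geq0$ be its length at the generic point of $S^H$. Then $n_U>0$ for some $U\subset V_\lambda$.

For a subalgebra $\mathfrak a\subset\g$ on which the form is non-degenerate, write $C_{\mathfrak a}$ for its Casimir element. Let $\Omega\in\g\ot\g$ be the Casimir tensor, and put
$$D=(g-1)(C_\g-C_\fk)-C_\fz.$$

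\begin{theorem}\label{thm-trace}
Let $X$ and $Y$ be neutral, with $X$ simple, and suppose $Q(X\ot Y)$ is defined. Then
$$\sum_Un_U\,\tr\big(D\ot1-\Omega\;\big|\;\Hom_H(U,X\ot Y)\big)=0.$$
\end{theorem}
\begin{proof}
\emph{Matrices over a Weyl algebra.} Complete $Z/\hbar^2$ at the image of $\phi$, giving $\hbar$ degree two. The Rees ring of this filtration is noetherian, being commutative and finitely generated modulo a central element of square zero. So completion is exact on finitely generated modules.

By the formal Darboux--Weinstein theorem, the completion of $Z/\hbar$ contains $\dim\cS$ functions with canonical brackets which restrict to coordinates on $\cS$. Let $\WW_0$ be the ring of power series in them. Any lifts satisfy the Weyl relations modulo $\hbar^2$. So they define a homomorphism to the completion of $Z/\hbar^2$ from $\WW=\WW_0[\hbar]/\hbar^2$, with product
$$f*f'=ff'+\tfrac\hbar2\sum\Pi^{ab}\,\partial_af\,\partial_bf'.$$
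Here $\Pi$ is the Poisson tensor of $\cS$.

Let $N$ be the completion of the right module $Q(X\ot Y)/\hbar^2$. Near a general point of $\cS$, the sheaf $Q_0(X\ot Y)$ has a finite filtration by free $\cO_\cS$-modules. So $N/\hbar$ is free over $\WW_0$, of some finite rank $m$. As $N$ is flat over $\CC[\hbar]/\hbar^2$, it is free of rank $m$ over $\WW$. The left action turns $a_i$ and $b_i$ into elements of $GL_m(\WW)$, and \eqref{eq-surface} becomes
$$\prod_i[a_i,b_i]=1+\hbar c,\qquad c=(2g-2)\,C_\g\ot1-2\Omega.$$

\emph{The determinant.} The group $GL_m(\WW)$ is an extension of $GL_m(\WW_0)$ by $\mathrm{Mat}_m(\WW_0)$. Pushing out along the trace gives a central extension by $\WW_0$. Its cocycle is
$$(h,h')\longmapsto\tfrac12\sum\Pi^{ab}\tr\big(u_a(h)\cdot h\,u_b(h')h^{-1}\big),\qquad u_a(h)=(\partial_ah)h^{-1}.$$
The reductions of $a_i$ and $b_i$ define a homomorphism $\pi\to GL_m(\WW_0)$. The value of the pulled back class on $[\Sigma]$ is the product of commutators of lifts, so
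\begin{equation}\label{eq-det}
\tr c=\pm\tfrac12\sum\Pi^{ab}\int_\Sigma\tr(u_a\cup u_b).
\end{equation}

We evaluate both sides over the fraction field of $\WW_0$. The right side is unchanged by a change of basis, which alters $u_a$ by a coboundary. It is additive over the diagonal blocks of a block triangular representation. Consider the restriction map
$$(\cO(S)\ot\End(X\ot Y))^H\longrightarrow\cO(S^H)\ot\End_H(X\ot Y).$$
For an element of its kernel, the non-leading coefficients of the characteristic polynomial vanish on $\cS$. By Cayley--Hamilton, the kernel acts nilpotently on $N/\hbar$. So we may take the diagonal blocks to be the spaces $F_U=\Hom_H(U,X\ot Y)$, each occurring $n_U$ times. On $F_U$, the group $\pi$ acts through the tautological family $\pi\to K$ over $S^H$, with $K$ acting on the factor $X$.

Define $T_U\in\End_K(\fk)$ by $\la T_Ux,x'\ra=\tr(xx'\,|\,F_U)$. The derivatives of the tautological family form a basis of $H^1(\pi,\fk)$, in which $\Pi$ is inverse to the cup product form. So the contribution of $F_U$ to the right side of \eqref{eq-det} is a universal constant times the trace of $T_U$ on $H^1(\pi,\fk)$. Both $H^0(\pi,\fk)$ and $H^2(\pi,\fk)$ are identified with $\fz$, so the Hopf trace formula gives
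$$\tr\big(T_U\,|\,H^1(\pi,\fk)\big)=(2g-2)\tr(T_U|\fk)+2\tr(T_U|\fz)=\tr\big((2g-2)C_\fk+2C_\fz\,\big|\,F_U\big).$$
Therefore
$$\sum_Un_U\tr(c\,|\,F_U)=\eta\sum_Un_U\tr\big((2g-2)C_\fk+2C_\fz\,\big|\,F_U\big),$$
where $\eta$ depends only on our normalizations.

To compute $\eta$, take $I'=0$, $I=E_\lambda$, $X=V_\lambda$ non-trivial and $Y$ trivial. By Lemma \ref{lem-flat} the leaf is then the open one, so $\fk=\g$ and $\fz$ acts by zero. Hence $\eta=1$, and the identity follows. (If $G$ is a torus, every term is zero.)
\end{proof}

\subsection{Positivity}
We conjugate $\phi$ so that $H$ is stable under the standard compact real structure of $G$. Then so is $K$. We give representations their invariant Hermitian forms.

\begin{proposition}\label{prop-pos}
Let $\mu$ be dominant, with $(2g-2)\rho-\mu\in\sum_{\alpha\in J}\QQ_{>0}\,\alpha$. Then $D$ is positive semi-definite on $V_\mu$.

Suppose $D$ vanishes on a non-zero $H$-isotypic component $V'$. Then, after conjugating $\phi$, there is a standard Levi subgroup $M\supset L_J$ such that $Z(M)\subset H\subset M$, the space $V'$ is the top component $V^M_\mu$, and $H$ acts on $V'$ by scalars.
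\end{proposition}
\begin{proof}
The operator $D$ commutes with $H$. Since $\fz$ is centralized by $H$, it acts on any isotypic component $V'$ by a single weight, which we identify with an element $\psi\in\fz$. Conjugating by the compact form, we may assume that $\psi$ is a real dominant element of the Cartan subalgebra. Let $M$ be its centralizer. As $\psi\in\fk\cap\mathfrak h$, both $H$ and $K$ lie in $M$. Hence $Z(M)$ centralizes both $\phi(\pi)$ and $H$, so $Z(M)\subset H\cap K$.

In particular $\rho-\rho_M\in\fz$, and it acts on $V'$ by $\la\psi,\rho-\rho_M\ra=\la\psi,\rho\ra$. Choose mutually adjoint root vectors with $\la e_\beta,f_\beta\ra=1$. Then $C_\g-C_\fm=2\sum f_\beta e_\beta+2(\rho-\rho_M)$, summed over the roots with $\la\beta,\psi\ra>0$. So on $V'$ we have
$$D=(g-1)(C_\fm-C_\fk)+(2g-2)\sum f_\beta e_\beta+\la\psi,(2g-2)\rho-\mu\ra+\la\psi,\mu-\psi\ra.$$
The first two terms are sums of Hermitian squares. The third is non-negative by hypothesis. The fourth is non-negative because $\la\psi,\psi\ra$ is an eigenvalue of $\psi$ on $V_\mu$, and the largest eigenvalue is $\la\psi,\mu\ra$.

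If $D$ vanishes on $V'$, then all four terms do. The third gives $L_J\subset M$, and the second gives $V'\subset V^M_\mu$. By the first, the orthogonal complement of $\fk$ in $\fm$ kills $V'$. As $V'$ is $\fk$-stable, it is $\fm$-stable, so $V'=V^M_\mu$ and $\fk$ acts on it irreducibly. Since $H$ commutes with $\fk$, it acts by scalars.
\end{proof}

\section{The isomorphism, and the classification}\label{sec-main}
We return to an arbitrary field $\K\supset\QQ(v)$. All our algebras and maps are defined over $\QQ(v)$. Vanishing, bijectivity and central simplicity are unaffected by extension of scalars in either direction. So in the next two proofs we may take $\K=\CC((\hbar))$.

\subsection{Minuscule weights}
\begin{theorem}\label{thm-simple}
If $\nu\in\Lambda\cap\QQ\Delta$ is $\Delta$-minuscule, then $E_\nu$ is simple with centre $\K$.
\end{theorem}
\begin{proof}
The algebra is non-zero by Lemma \ref{lem-flat}. Let $I'$ be a proper ideal, and apply Section \ref{sec-trace} with $I=E_\nu$. Choose $U\subset V_\nu$ with $n_U>0$. By Theorem \ref{thm-trace} for $X=V_\nu$ and trivial $Y$, and by Proposition \ref{prop-pos} with $J=\Delta$, the group $H$ acts on $V_\nu$ by scalars. So $\fk$ contains each simple factor of $\g$ which acts non-trivially on $V_\nu$.

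Let $\fs$ be any other simple factor, with highest root $\vartheta$. Suppose first that $\fs^H=0$, so that $\fk$ acts on $\fs$ by zero. Take $X=\fs$ and $Y=\fs\ot V_\nu$. Then $D$ acts on $X$ by $(g-1)\la\vartheta,\vartheta+2\rho\ra$, while $\Omega\le\la\vartheta,\vartheta\ra$. So $D\ot1-\Omega$ is positive definite. Since $U$ occurs in $X\ot Y$, this contradicts Theorem \ref{thm-trace}.

Hence $\fs^H\neq0$. Take $X=\fs$ and $Y=V_\nu$, so that $\Omega=0$. Proposition \ref{prop-pos} applies to $\vartheta$, since $\vartheta\le2\rho$. As $\fs^H\ot U$ is $U$-isotypic, Theorem \ref{thm-trace} forces $D$ to vanish on $\fs^H$. On this component $\psi=0$, so $M=G$ and $\fs^H=\fs$.

We have shown that $\fk=\g$, so the reduction of $E_\nu/I'$ is supported on all of $\X$. The reduction of $E_\nu$ is torsion-free over $\cO(\X)$ and generically simple, so the reduction of $I'$ is zero. By Theorem \ref{thm-detect}, $I'=0$.

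Finally let $z\in E_R(V_\nu)$ be central. Its reduction is a scalar function on $\X$ which Poisson commutes with all functions, and is therefore constant. Subtracting the constant, dividing by $\hbar$ and repeating, we find $r\in R$ such that $z-r$ is divisible by every power of $\hbar$. Such elements form a proper ideal of $E_\nu$, so $z=r$.
\end{proof}

\subsection{The strata}
\begin{theorem}\label{thm-iso}
If $\lambda$ is not critical, then $I_{<\lambda}=E_\lambda$. If $\lambda=\chi_J+\nu$ is critical, then $\tau_J$ induces an isomorphism
$$E_\lambda/I_{<\lambda}\xrightarrow{\ \sim\ }E^{L_J}_\nu.$$
In that case $I_{<\lambda}$ is a maximal ideal, and it contains every morphism factoring through some $V_\mu$ with $\mu\not\geq\lambda$.
\end{theorem}
\begin{proof}
Suppose $I$ is an ideal of $E_\lambda$ strictly containing $I'=I_{<\lambda}$. Define $J$ as in Proposition \ref{prop-bound}, which shows in particular that $V_\lambda$ is neutral. Apply Section \ref{sec-trace}, and choose $U\subset V_\lambda$ with $n_U>0$. By Theorem \ref{thm-trace} and Proposition \ref{prop-pos}, the $U$-isotypic component of $V_\lambda$ is $V^M_\lambda$ for some $M\supset L_J$, and $H$ acts on it by a character. Let $e\in\End_H(V_\lambda)$ be the projection onto it. Over the slice, $eQ_0(V_\lambda)\neq0$.

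The module $U$ cannot occur in any $V_\mu$ with $\mu<\lambda$. Otherwise $e$ would factor through copies of $V_\mu$, and would act by zero.

If $\lambda$ were not minuscule for $M$, there would be an $M$-dominant weight $\mu<\lambda$ of $V^M_\lambda$. It is automatically dominant for $G$. Every weight of $V^M_\mu$ is a weight of $V^M_\lambda$, so the semisimple elements of $H$ act on both by the same scalars. These elements are dense in $H$, so $U$ would occur in $V_\mu$. Hence $\lambda$ is minuscule for $M$. By the definition of $J$ we get $M=L_J$, and $\lambda$ is critical. Taking $I=E_\lambda$ proves the first claim.

Now let $\lambda$ be critical, and write $L=L_J$. By Theorem \ref{thm-res} and Lemma \ref{lem-comb}(2), $\tau_J$ is surjective and kills every morphism factoring through $V_\mu$ with $\mu\not\geq\lambda$. Its target is simple, by Theorem \ref{thm-simple} for $L$. It remains to prove that $\ker\tau_J=I_{<\lambda}$.

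If not, apply the discussion above to $I=\ker\tau_J$. Choose a dominant cocharacter $\gamma$ of $Z(L)$ with centralizer $L$. It is central in $H$, and so grades $\cO(S)$. Let $\mathfrak a\subset\cO(S)$ be the ideal generated by the functions of negative weight, and let $\mathfrak n^-\subset\g$ be the negative part. The cotangent space of $S$ at $\phi$ is a summand of $\g^{2g}$. So after shrinking $S$, the ideal $\mathfrak a$ is generated by the images of finitely many $H$-maps $\mathfrak n^-\to\cO(S)$.

Let $f\in(\cO(S)\ot\End V_\lambda)^H$ be the reduction of an element of $I_R$. The entries of $ef(1-e)$ have negative weight. The entries of $efe$ have weight zero, and by Remark \ref{rem-trans} they vanish on the fixed scheme $S^\gamma\subset\Hom(\pi,L)$. So they are sums of products of functions of opposite non-zero weights. Thus every entry of $ef$ lies in $\mathfrak a$. Since $H$ is reductive, $ef$ is a sum of equivariant maps which factor through $\cO(S)\ot V^L_\lambda\ot\mathfrak n^-$.

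The simple $L$-constituents of $V^L_\lambda\ot\mathfrak n^-$ have highest weights $\lambda-\beta$, where $\beta$ is a positive root outside $L$. By Lemma \ref{lem-comb}(1) we have $\la\lambda,\beta^\vee\ra\geq2$, so $\lambda-\beta$ is a non-extremal weight of $V_\lambda$. Its dominant conjugate $\mu$ therefore satisfies $\mu<\lambda$. The extremal vector of weight $\lambda-\beta$ in $V_\mu$ generates $V^L_{\lambda-\beta}$.

Hence $ef$ is a sum of maps factoring through modules $V_\mu$ with $\mu<\lambda$. It lies in the pull-back of the reduction of $I_{<\lambda}$. So $eQ_0(V_\lambda)=0$ over the slice, which is a contradiction.
\end{proof}

\subsection{Simple modules and prime ideals}
We regard $\cC$ as the algebra $\bigoplus\cC(V_\mu,V_{\mu'})$, with idempotents $1_\mu$. We use two standard facts. Evaluation at $V_\lambda$ is a bijection from the simple modules having $\lambda$ as a type to the simple $E_\lambda$-modules. A prime ideal $\cP$ not containing $1_\lambda$ is recovered from $\cP\cap E_\lambda$ as $\{f:1_\lambda\cC f\cC1_\lambda\subset\cP\}$. For critical $\lambda$, put
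$$\cP_\lambda=\{f:1_\lambda\cC f\cC1_\lambda\subset I_{<\lambda}\}.$$

\begin{theorem}\label{thm-class}\
\begin{enumerate}
\item Every simple $\cC$-module has a least type, which is critical. Evaluation at $V_\lambda$ is a bijection from the simple modules with least type $\lambda=\chi_J+\nu$ to the simple $E^{L_J}_\nu$-modules. All these $\cC$-modules have annihilator $\cP_\lambda$.
\item The prime ideals of $\cC$ are the $\cP_\lambda$, and $\cP_{\lambda'}\subset\cP_\lambda$ if and only if $\lambda'\le\lambda$.
\item The category of $\cC$-modules has a finite filtration by Serre subcategories whose successive quotients are the categories of $E^{L_J}_\nu$-modules, one for each critical weight.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) A minimal type $\lambda$ of a non-zero module $M$ is critical, because $I_{<\lambda}$ kills $M(V_\lambda)$. Now let $\lambda$ be critical, and let $M$ be any simple module such that $M(V_\lambda)$ is non-zero and killed by $I_{<\lambda}$. If $\mu$ is a type of $M$, then $M$ is generated by each of $M(V_\lambda)$ and $M(V_\mu)$. So some morphism factoring through $V_\mu$ acts non-trivially on $M(V_\lambda)$, and $\mu\geq\lambda$ by Theorem \ref{thm-iso}. This gives the least type and the bijection. The annihilator of $M$ is a prime ideal which meets $E_\lambda$ in the maximal ideal $I_{<\lambda}$, so it is $\cP_\lambda$.

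(2) Given a prime $\cP$, choose $\lambda$ minimal with $1_\lambda\notin\cP$. Then $\cP\cap E_\lambda$ is a proper ideal containing $I_{<\lambda}$. So $\lambda$ is critical and $\cP=\cP_\lambda$. If $\cP_{\lambda'}\subset\cP_\lambda$, then $1_\lambda\notin\cP_{\lambda'}$, and $\lambda\geq\lambda'$ by (1).

Conversely let $\lambda'<\lambda$, with associated subsets $J\subset J'$, and put $V=V_\lambda\oplus V_{\lambda'}$. By Lemma \ref{lem-comb}, Theorem \ref{thm-res} applies to $V$ and $J'$. The target of $\tau_{J'}$ is prime, by Corollary \ref{cor-prime} for $L_{J'}$. So $\ker\tau_{J'}$ is a prime ideal of $E(V)$ meeting $E_{\lambda'}$ in $I_{<\lambda'}$, and it must equal $\cP_{\lambda'}\cap E(V)$. By Remark \ref{rem-trans},
$$\cP_{\lambda'}\cap E_\lambda\subset\ker\tau_J=I_{<\lambda},$$
and hence $\cP_{\lambda'}\subset\cP_\lambda$.

(3) List the critical weights $\lambda_1,\ldots,\lambda_r$ in an order refining dominance. Let $\mathcal M_k$ consist of the modules vanishing on $V_{\lambda_j}$ for all $j<k$, so that $\mathcal M_{r+1}=0$. Then $\mathcal M_k/\mathcal M_{k+1}$ is the category of modules over the quotient of $E_{\lambda_k}$ by the morphisms factoring through those $V_{\lambda_j}$. This ideal lies in $I_{<\lambda_k}$ by Theorem \ref{thm-iso}. It contains $I_{<\lambda_k}$, because a module in $\mathcal M_k$ has no minimal type below $\lambda_k$, and hence no type below $\lambda_k$.
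\end{proof}

\begin{example}
For $GL_N$ we always have $\nu=0$. The critical weight of a composition $(n_1,\ldots,n_k)$ is a stack of rectangles. The $i$th rectangle has $n_i$ rows, each of length
$$(g-1)\big((n_{i+1}+\cdots+n_k)-(n_1+\cdots+n_{i-1})\big).$$
The skein category has a unique maximal ideal, and the quotient by it is Morita equivalent to the skein algebra of the maximal torus, a quantum torus of rank $2gN$.
\end{example}

\begin{example}
For $SL_N$, a composition contributes $\gcd(n_1,\ldots,n_k)$ critical weights. A block whose central character generates $\ZZ/N\ZZ$ contains only one, so it is Morita equivalent to a simple algebra. For $SL_2$ the critical weights are $0$, $1$ and $2g-2$. The corresponding simple algebras are the skein algebra, the one-point skein algebra, and a quantum torus of rank $2g$.
\end{example}

\begin{thebibliography}{GJV2}
\bibitem[BFR1]{BFR1} S. Baseilhac, M. Faitg, P. Roche, \emph{Noetherian and affine properties of quantum moduli and $\g$-skein algebras}, arXiv:2302.00396.
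\bibitem[BFR2]{BFR2} S. Baseilhac, M. Faitg, P. Roche, \emph{On the structure and representations of quantum graph algebras at roots of unity}, arXiv:2601.08789.
\bibitem[BGR]{BGR} G. Bellamy, S. Gunningham, S. Raskin, \emph{Projective generation for equivariant $D$-modules}, Transform. Groups 27 (2022).
\bibitem[BG]{BG} P. Bellingeri, S. Gervais, \emph{Surface framed braids}, Geom. Dedicata 159 (2012); arXiv:1001.4471.
\bibitem[BBJ1]{BBJ1} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. 11 (2018).
\bibitem[BBJ2]{BBJ2} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018).
\bibitem[Co]{Co} J. Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. 414 (2023).
\bibitem[CBS]{CBS} W. Crawley-Boevey, P. Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem}, Adv. Math. 201 (2006).
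\bibitem[ES]{ES} P. Etingof, T. Schedler, \emph{Poisson traces and $D$-modules on Poisson varieties}, with an appendix by I. Losev, Geom. Funct. Anal. 20 (2010).
\bibitem[GaJS]{GaJS} I. Ganev, D. Jordan, P. Safronov, \emph{The quantum Frobenius for character varieties and multiplicative quiver varieties}, arXiv:1901.11450.
\bibitem[Go1]{Go1} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem[Go2]{Go2} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
\bibitem[GJS]{GJS} S. Gunningham, D. Jordan, P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem[GJV1]{GJV1} S. Gunningham, D. Jordan, M. Vazirani, \emph{Quantum character theory}, arXiv:2309.03117.
\bibitem[GJV2]{GJV2} S. Gunningham, D. Jordan, M. Vazirani, \emph{Skeins on tori}, arXiv:2409.05613.
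\bibitem[JLSS]{JLSS} D. Jordan, I. Le, G. Schrader, A. Shapiro, \emph{Quantum decorated character stacks}, arXiv:2102.12283.
\bibitem[JR]{JR} D. Jordan, I. Romaidis, \emph{Finiteness and holonomicity of skein modules}, arXiv:2509.22313.
\bibitem[JV]{JV} D. Jordan, M. Vazirani, \emph{The rectangular representation of the double affine Hecke algebra via elliptic Schur--Weyl duality}, arXiv:1708.06024.
\bibitem[Li]{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. 78 (1993).
\bibitem[LS]{LS} M. Liebeck, A. Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. 159 (2005).
\bibitem[Lun]{Luna} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Quantum groups at roots of 1}, Geom. Dedicata 35 (1990).
\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
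\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Compatibility of $t$-structures for quantum symplectic resolutions}, Duke Math. J. 165 (2016).
\bibitem[OR]{OR} R. Orellana, A. Ram, \emph{Affine braids, Markov traces and the category $\cO$}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.
\bibitem[Ru]{Ru} I. Runkel, \emph{String-net models for nonspherical pivotal fusion categories}, J. Knot Theory Ramifications 29 (2020).
\bibitem[\v SV]{SVdB} \v S. \v Spenko, M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017).
\bibitem[Vo]{Vo} D. Vogan, \emph{The algebraic structure of the representation of semisimple Lie groups I}, Ann. of Math. 109 (1979).
\end{thebibliography}
\end{document}
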